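\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\avg}{avg}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cR{\mathcal R}
\newcommand\La{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\ms{\mathsf s}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
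\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\up}[1]{^{(#1)}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Absence of full many-body localization]{Absence of full many-body localization in the random XXZ model with exponentially decaying exchange in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spin-$\frac12$ XXZ model on $\Z^d$ in a random magnetic field, with additional random two-body exchange couplings that are arbitrarily weak and decay exponentially at an arbitrary rate. For $d\ge2$ we prove that the model is not fully many-body localized, for any anisotropy and any disorder strength: it cannot be diagonalized by unitaries that are quasi-local uniformly in the volume, even if their tails are only required to be summable. The same holds for $d=1$ when the couplings decay like a stretched exponential or a power. These are the geometries in which the avalanche argument predicts an instability at every disorder strength. The proof makes no assumption on thermalization or level statistics. It shows that distant integrals of motion, if they existed, could be set so as to bring a local transition into exact resonance.
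\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Whether Anderson localization survives at a positive density of interacting particles is a central question in the theory of disordered quantum systems. Perturbative arguments \cite{BAA,GMP} suggest that it can, and the resulting phase is known as many-body localization (MBL). In its standard description \cite{SPA,HNO,Imb}, a spin system is \emph{fully MBL} if its Hamiltonian is diagonalized by a unitary $U$ such that conjugation by $U$ and by $U^*$ sends local observables to quasi-local ones, uniformly in the volume. The dressed spins $U\sigma^z_xU^*$, called l-bits, are then a complete set of commuting quasi-local integrals of motion. See \cite{Huv} for a mathematical introduction based on this definition.

The rigorous evidence for localization comes from spin chains. Imbrie \cite{Imb} constructed $U$ under an assumption on level statistics. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} constructed it without that assumption on rare intervals, and deduced the absence of normal heat conduction. Elgart and Klein \cite{EK1} formulated localization for the random XXZ chain as a quasi-locality property and proved it in every fixed energy interval, in a parameter region depending on the interval. They later derived slow propagation of information in such intervals \cite{EK2,EK3}. These results leave open when quasi-locality can hold at all energies in a large system.

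The avalanche argument of De Roeck and Huveneers \cite{DH} (see also \cite{DI}, and \cite{CPLS} for a related boundary instability) proposes an answer. It predicts that full MBL is impossible at every disorder strength if $d\ge2$, and also if $d=1$ and the interactions decay more slowly than exponentially. The argument assumes that a growing thermal inclusion obeys random matrix theory at all scales. Numerical work has reported l-bits in two and three dimensions \cite{WPS,CVC}, and resonance counting \cite{Yao} finds no obstruction for rapidly decaying power laws. The published obstructions that we know of concern other situations: non-abelian symmetries \cite{PV}, conserved quantities with strictly local densities \cite{Shi,Hok}, and bounds on iterated commutators that are stronger than the existence of l-bits \cite{Sir}.

We prove the predicted absence of full MBL for a two-body, particle conserving Hamiltonian. To the XXZ model in a random field we add exchange couplings between all pairs of spins, with independent random amplitudes. For $d\ge2$ their size may be $\epsilon\exp(-\kappa\abs{x-y})$, with any $\epsilon,\kappa>0$. We show that the resulting Hamiltonians $H^\La$ have no diagonalizing unitaries with
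\begin{equation}\label{intro}
\E\dist\big(U_\La^{\pm1}\sigma^j_xU_\La^{\mp1},\cA_{[x]_r}\big)\le Cr^{-d-1}
\end{equation}
uniformly in $\La$ and $x$, where $\cA_{[x]_r}$ is the algebra of observables within distance $r$ of $x$ (Corollary~\ref{cor}). This follows from a theorem in infinite volume in which no rate of quasi-locality is assumed (Theorem~\ref{thm}).

The mechanism is as follows. The energy cost of flipping a few l-bits depends on the values of all the others. About $(\log s^{-1})^d$ of them are coupled to the flip with strength at least $s$, while only about $\log s^{-1}$ binary choices are needed to adjust a number to precision $s$. For $d\ge2$ one should therefore be able to make the cost exactly zero. But an exact resonance with a nonzero matrix element cannot persist for uncountably many values of the corresponding coupling. In physics, the shifting of resonances by other spins is called spectral diffusion \cite{GMPB}. The adjustment of a number by successively smaller terms is the classical greedy argument for sets of subsums, and the exceptional l-bit configurations play the role of the exceptional coupling constants in \cite{Gor,dRMS}.

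The difficulty is that the hypothetical l-bits are arbitrary. They need not be close to the spins or depend regularly on the couplings, and their effective interactions could cancel the bare ones. We therefore add a small random increment to the couplings at each dyadic energy scale, so small that the law of the Hamiltonian hardly changes. We measure the progress by counting singular values of a frequency-filtered local observable, a quantity that does not refer to l-bits. Each step is analyzed with the l-bits of a reference Hamiltonian, chosen before the increment is drawn.

Two limitations should be stated. We use the random tails of the couplings, so strictly nearest-neighbor models are not covered. We also do not prove thermalization. Quasi-locality is measured in operator norm, as in \cite{DGHP,Huv}, and the resonant configurations that contradict it may be atypical.

Section~\ref{secmodel} contains the model and the results, and Section~\ref{seckey} the tools. Theorem~\ref{thm} is proved in Section~\ref{secproof} and Corollary~\ref{cor} in Section~\ref{seccor}. An averaging estimate is proved in Appendix~\ref{app}. We write $X=Y+O(\delta)$ if $\norm{X-Y}\le C\delta$. Here and below $C$ is an absolute constant, not always the same; other dependences are shown by subscripts.

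\section{Model description and main results}\label{secmodel}

\subsection{Model description}

For finite $K\subset\Z^d$ let $\cA_K$ be the algebra of operators on $\bigotimes_{x\in K}\mathbb C^2$. Elements of $\bigcup_K\cA_K$ are called local. The norm completion $\cA$ of this union is the quasi-local algebra. It has trivial center and a unique tracial state $\tr$, which is faithful. We write $S_y$ for the translation of $\cA$ by $y$, $\abs x$ for the maximum norm, and $[x]_r=\{y:\abs{y-x}\le r\}$. The normalized partial trace $\Pi_{x,r}:\cA\to\cA_{[x]_r}$ is a trace preserving contraction, and $\norm{A-\Pi_{x,r}A}\le2\dist(A,\cA_{[x]_r})$.

Let $\sigma^j_x$, $j=1,2,3$, be the Pauli matrices at $x$ and $\sigma_x^\pm$ the ladder operators. We set
\[
Z_x=\sigma^3_x,\qquad \mathcal N_x=\tfrac12(1-Z_x),\qquad F_{xy}=\sigma_x^+\sigma_y^-+\sigma_x^-\sigma_y^+ .
\]
For finite $\La\subset\Z^d$ we consider
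\begin{equation}\label{H}
\begin{aligned}
H^\La={}&-\sum_{\langle x,y\rangle\subset\La}\Big(\tfrac14Z_xZ_y+\tfrac1{2\Delta}F_{xy}\Big)+\lambda\sum_{x\in\La}\omega_x\mathcal N_x\\
&+\sum_{\{x,y\}\subset\La}\Big(f(x-y)\,g_{xy}Z_xZ_y+\tilde f(x-y)\,\tilde g_{xy}F_{xy}\Big).
\end{aligned}
\end{equation}
The first sum is over nearest neighbors and the last over all pairs of distinct sites. For $d=1$ and $\Delta>1$, the first line is the chain studied in \cite{EK1}, up to a constant and boundary fields.

\begin{definition}\label{defmodel}
We call \eqref{H} the random XXZ model with exchange tails if $\Delta\in\R\setminus\{0\}$, $\lambda>0$, and the following hold.
\begin{enumerate}
\item The variables $\omega_x$, $g_{xy}$, $\tilde g_{xy}$ are independent and take values in $[-1,1]$. Within each of the three families they have a common density, and the density of $g_{xy}$ has bounded variation on $\R$.
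\item The functions $f,\tilde f:\Z^d\setminus\{0\}\to\R$ are even, summable and nowhere zero, and there are $\epsilon>0$ and $0<\beta<d$ such that
\begin{equation}\label{tail}
\abs{f(z)}\ge\epsilon\exp(-\abs z^\beta)\quad\text{for all } z\ne0 .
\end{equation}
\end{enumerate}
\end{definition}

For $d\ge2$, any nonzero multiple of $\exp(-\kappa\abs z)$ satisfies \eqref{tail}. For $d=1$, stretched exponentials and powers do. The function $\tilde f$ may decay arbitrarily fast.

We denote the collection of all the random variables by $\omega$ and its law by $\P$. We regard $\P$ as a measure on the compact space $\Omega$ in which each coordinate ranges over $[-2,2]$. For $\omega\in\Omega$ the limits
\[
\tau_t^\omega(A)=\lim_{\La\uparrow\Z^d}\exp(itH^\La)A\exp(-itH^\La),\qquad A\in\cA,
\]
exist and form a strongly continuous group of automorphisms \cite[Theorem~6.2.4]{BR}. The commutator series in that proof is dominated termwise, uniformly in $\omega$. Hence the convergence is uniform in $\omega$, and $\tau^\omega_t(A)$ is jointly continuous. We have $\tau^{\vartheta_y\omega}=S_{-y}\tau^\omega S_y$, where $\vartheta_y$ is the shift on $\Omega$.

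Let $\cD_0$ be the $C^*$-algebra generated by the $Z_x$. The group $\Aut(\cA)$ of $*$-automorphisms of $\cA$ is Polish in the topology of pointwise norm convergence.

\begin{definition}
An \emph{l-bit algebra} for $\omega$ is an algebra $\cD=\alpha(\cD_0)$, with $\alpha\in\Aut(\cA)$, whose elements are fixed by $\tau^\omega$. A \emph{stationary l-bit structure} is a probability measure $\mathbf P$ on $\Omega\times\Aut(\cA)$ with first marginal $\P$, invariant under the maps $(\omega,\alpha)\mapsto(\vartheta_y\omega,S_{-y}\alpha S_y)$, such that $\alpha(\cD_0)$ is almost surely an l-bit algebra for $\omega$.
\end{definition}

Thus $\alpha$ may depend on $\omega$ in any measurable way, and on additional randomness.

\subsection{Main results}

L-bits are meant to account for the memory that a localized system keeps of its initial magnetization. In the random XXZ model with exchange tails they cannot do so.

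\begin{theorem}[No l-bits with memory]\label{thm}
Consider the model of Definition~\ref{defmodel}. For every stationary l-bit structure we have, almost surely,
\[
\tr(Z_0D)=0\quad\text{for all } D\in\alpha(\cD_0).
\]
\end{theorem}

When the l-bits have summable tails, conservation of the particle number forces a nonzero overlap with the spins. This gives the following consequence.

\begin{corollary}[No quasi-local diagonalization]\label{cor}
Consider the model of Definition~\ref{defmodel}, and let $\zeta\ge0$ satisfy $\sum_{r\ge1}r^{d-1}\zeta(r)<\infty$. Then for every sufficiently large cube $\La$ there is no random unitary $U\in\cA_\La$ such that $U^*H^\La U\in\cD_0$ almost surely and
\begin{equation}\label{ql}
\E\dist\big(U\sigma^j_xU^*,\cA_{[x]_r}\big)\le\zeta(r),\qquad
\E\dist\big(U^*\sigma^j_xU,\cA_{[x]_r}\big)\le\zeta(r)
\end{equation}
for all $x\in\La$, $j=1,2,3$ and $r\ge1$.
\end{corollary}

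\begin{remark}
The proof of the theorem does not use the form of the nearest-neighbor sum in \eqref{H}, which can be replaced by any translation invariant interaction of finite range. The corollary also remains true if that interaction conserves the particle number. So for $d\ge2$ no such model in a random field has a fully MBL phase that is stable under weak, exponentially decaying two-body perturbations.
\end{remark}

\section{Key ingredients for the proofs}\label{seckey}

\subsection{Some conventions}

We write $M_T(A)=\frac1T\int_0^T\tau_t(A)\,dt$, with a superscript $\omega$ when needed. An observable fixed by $\tau$ is called conserved. Dividing a time interval into pieces of length $T$ gives
\begin{equation}\label{blocks}
\Big\lVert\int_0^t\tau_u(A)\,du\Big\rVert\le\abs t\norm{M_T(A)}+T\norm A .
\end{equation}
For $U=U^*\in\cA$, $\tau^U$ is the dynamics whose generator is that of $\tau$ plus $i[U,\cdot\,]$. If the Hamiltonians of $\omega'$ and $\omega$ differ by an absolutely convergent sum $U$, then $\tau^{\omega'}=(\tau^\omega)^U$.

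Spectral projections are taken in the von Neumann algebra $\cR$ generated by $\cA$ in the representation given by $\tr$. We write $\cD''$ for the weak closure of $\cD$ in $\cR$.

Several events below are defined by one quantifier over a Polish space. They are analytic or coanalytic, hence measurable \cite[Theorem~21.10]{Kec}. Before using one in a further definition, we replace it by a Borel subset of the same measure.

\subsection{Transitions and their frequencies}

Let $\cD=\alpha(\cD_0)$ be an l-bit algebra, and let $u_B=\alpha(\prod_{x\in B}Z_x)$. The norm limit
\begin{equation}\label{pinch}
\cE(A)=\lim_{K\uparrow\Z^d}2^{-\abs K}\sum_{B\subset K}u_BAu_B
\end{equation}
is the diagonal part of $A$ in the l-bit basis. It is the conditional expectation onto $\cD$, characterized by $\tr(D\,\cE(A))=\tr(DA)$ for $D\in\cD$. Consequently $\cE\circ\tau_t=\cE$. By \eqref{pinch}, $\cD$ is maximal abelian in $\cA$.

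A \emph{transition} is a partial isometry $e\in\cA$ with $e\cD e^*\subset\cD$ and $e^*\cD e\subset\cD$. We write $p=e^*e\in\cD$. Products and adjoints of transitions are transitions. The characterization of $\cE$ gives
\begin{equation}\label{equiv}
\cE(e^*Ae)=e^*\cE(A)e .
\end{equation}

\begin{lemma}\label{lemfreq}
Every transition $e$ has a \emph{frequency} $\nu_e=\nu_e^*\in p\cD$, such that $\tau_t(e)=e\exp(it\nu_e)$ for all $t$.
\end{lemma}

\begin{proof}
Let $D\in\cD$ and $D'=eDe^*$. Then $eD=D'e$ and $e^*D'=De^*$. Applying $\tau_t$ to the first identity shows that $k_t=e^*\tau_t(e)$ commutes with $D$. Hence $k_t\in p\cD$. Since $ee^*$ is conserved, $\tau_t(e)=ek_t$ and $k_t^*k_t=p$. It follows that $k_t$ is a norm continuous unitary group in $p\cD$, so it has a bounded generator in $p\cD$.
\end{proof}

The algebra $\cD$ consists of the continuous functions on the Cantor set of l-bit configurations. The function $\nu_e$ is the energy cost of the transition.

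\subsection{Absence of exact resonances}

Suppose that $Q$ is conserved by $\tau$ and $Q'$ by $\tau^U$. Then $\tau_T(Q')-Q'=-i\int_0^T\tau_t([U,Q'])\,dt$, and the left side has norm at most $2\norm{Q-Q'}$. Therefore
\begin{equation}\label{two}
\norm{M_T([U,Q])}\le\big(2T^{-1}+2\norm U\big)\norm{Q-Q'} .
\end{equation}

\begin{lemma}\label{lemnores}
For almost every $\omega$ the following holds for every l-bit algebra $\cD$ for $\omega$ and every $V$ of the form $Z_x$ or $F_{xy}$.
\begin{enumerate}
\item $M_T(V)\to\cE(V)$ in norm as $T\to\infty$.
\item Let $e$ be a transition with $e^2=0$. Then $\cE(e^*V)$ vanishes at every l-bit configuration at which $p=1$ and $\nu_e=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a dynamics $\tau$. Call $h\in\R$ bad if $\tau^{hV}$ has a conserved $Q_h$ for which $\limsup_T\norm{M_T([V,Q_h])}>0$, the average being taken with $\tau^{hV}$. Suppose there are uncountably many bad values. Then for uncountably many of them the $\limsup$ exceeds a common $c>0$. Since $\cA$ is separable, two of these satisfy $2\norm V\norm{Q_h-Q_{h'}}<c$. This contradicts \eqref{two}, applied to $\tau^{hV}$ with $U=(h'-h)V$ and $T\to\infty$.

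Conditionally on the other variables, the coefficient of $V$ in the Hamiltonian has no atoms. So almost surely $M_T([V,Q])\to0$ for all conserved $Q$. In particular $M_T(V-u_BVu_B)\to0$, and (i) follows from \eqref{pinch}.

For (ii), note that $e^*\tau_t(V)=\tau_t(\exp(it\nu_e)e^*V)$, so $\cE(e^*\tau_t(V))=\exp(it\nu_e)\cE(e^*V)$. We evaluate this at the given configuration and average over $t$. By (i), $\cE(e^*V)$ agrees there with $\cE(e^*)\cE(V)$. Finally $\cE(e)=ee^*\cE(e)p=0$, because $p\,ee^*=0$.
\end{proof}

\subsection{Weak perturbations}

The next lemma, proved in Appendix~\ref{app}, replaces a weak perturbation by its time average.

\begin{lemma}\label{lemavg}
Let $U,D\in\cA$ be self-adjoint with norms at most $3s$, and let $D$ be conserved. If $M_{\delta/s}(U)=D+O(\delta s)$, then for all $\norm A\le1$ and $t\in\R$,
\[
\tau^U_t(A)=\exp(itD)\tau_t(A)\exp(-itD)+O\big(\delta(1+s\abs t)^2\big).
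\]
\end{lemma}

\subsection{Counting singular values}

For $X\in\cR$ let $N(X)=\tr\chi_{(1/2,\infty)}(\abs X)$. Two projections in $\cR$ whose ranges meet only in $0$ have traces adding up to at most one. Hence, for every projection $q\in\cR$,
\begin{align}
qX^*Xq\ge\tfrac13q\quad&\Longrightarrow\quad N(X)\ge\tr q,\label{Nlow}\\
\norm{X(1-q)}\le\tfrac12\quad&\Longrightarrow\quad N(X)\le\tr q.\label{Nup}
\end{align}
These bounds tolerate a fixed error in norm, however small $\tr q$ is.

\subsection{Adjusting an average}

We write $\avg_{z\in K}$ for the arithmetic mean over $K$. The following lemma shows that, within any set of configurations that is not too small, the mean of a few randomly chosen integrals of motion can be given a prescribed value.

\begin{lemma}\label{lemsteer}
Let $0<v\le1$ and $0<\delta\le v/44$. Let $K\subset\Z^d$ be finite, and let $b_z\in\cD$, $z\in K$, be self-adjoint traceless contractions with
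\begin{equation}\label{steer1}
\avg_{z\in K}\tr b_z^2\ge v-\delta,\qquad\avg_{z\in K}\norm{b_z-\Pi_{z,\ell}b_z}\le\delta .
\end{equation}
Let $q\in\cD''$ be a nonzero projection and $J\ge1$ an integer such that
\begin{equation}\label{steer2}
2(2\ell+1)^{2d}\abs{\log(\delta^{2J}\tr q)}\le\delta^2\abs K .
\end{equation}
Let $\abs t\le v/8$, and let $z_1,\dots,z_J$ be independent and uniform in $K$. Then, with probability at least $1-C_v\exp(-\delta vJ/4)$, there is a projection $q'\le q$ in $\cD''$ with
\[
\tr q'\ge\delta^{2J}\tr q\qquad\text{and}\qquad\Big\lVert\Big(\frac1J\sum_{j=1}^Jb_{z_j}-t\Big)q'\Big\rVert\le2\delta .
\]
\end{lemma}

\begin{proof}
Let $\tilde q$ be any projection with $\tr\tilde q\ge\delta^{2J}\tr q$, and set $\langle A\rangle=\tr(\tilde qA)/\tr\tilde q$. Suppose $Y$ is a sum of at most $\abs K$ traceless self-adjoint contractions with disjoint supports. By Jensen's inequality and the product structure of the trace,
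\[
\exp(h\langle Y\rangle)\le\frac{\tr\exp(hY)}{\tr\tilde q}\le\frac{\exp(h^2\abs K/2)}{\tr\tilde q}\qquad(h>0).
\]
Thus $\langle Y\rangle\le(2\abs K\abs{\log\tr\tilde q})^{1/2}$. We split $K$ into its residue classes modulo $2\ell+1$, choose signs, and use \eqref{steer2}. This gives $\avg_z\abs{\langle X_z\rangle}\le\delta$ for any traceless self-adjoint contractions $X_z\in\cA_{[z]_\ell}$. Taking $X_z=\Pi_{z,\ell}b_z$, and then $X_z=(\Pi_{z,\ell}b_z)^2-\tr(\Pi_{z,\ell}b_z)^2$, we obtain
\begin{equation}\label{moments}
\avg_z\abs{\langle b_z\rangle}\le2\delta,\qquad\avg_z\langle b_z^2\rangle\ge v-6\delta .
\end{equation}

Divide $[-1,1]$ into at most $3/\delta$ intervals of length at most $\delta$. Call an interval $I$ heavy for $z$ if $\langle\chi_I(b_z)\rangle\ge\delta^2$. The other intervals have total weight at most $3\delta$. Let $y_z^+$ be the largest and $y_z^-$ the smallest endpoint of a heavy interval. The function $(b-y^+_z)(1+b)$ is nonpositive on heavy intervals and at most $4$ on $[-1,1]$. Hence $y_z^+\ge\langle b_z^2\rangle-2\abs{\langle b_z\rangle}-12\delta$, and the same bound holds for $-y_z^-$. By \eqref{moments},
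\begin{equation}\label{drift}
\avg_z(\pm y_z^\pm)\ge v-22\delta\ge v/2 .
\end{equation}

Set $q_0=q$ and $R_0=Jt$. Given $q_{j-1}$ and $R_{j-1}$, apply the above with $\tilde q=q_{j-1}$. Let $y_j=y_{z_j}^+$ if $R_{j-1}\ge0$ and $y_j=y^-_{z_j}$ otherwise, and let $I_j$ be a heavy interval with endpoint $y_j$. Put $q_j=q_{j-1}\chi_{I_j}(b_{z_j})$ and $R_j=R_{j-1}-y_j$. Then $\tr q_j\ge\delta^2\tr q_{j-1}$ and $\norm{(b_{z_j}-y_j)q_j}\le\delta$.

Let $h=v/4$. If $\abs{R_{j-1}}\ge1$, then \eqref{drift} shows that the conditional expectation of $\exp(h\abs{R_j}-h\abs{R_{j-1}})$ is at most $1-hv/2+h^2\le\exp(-hv/4)$. Otherwise $\abs{R_j}\le2$. Since $\abs{R_0}\le Jv/8$, iteration gives $\E\exp(h\abs{R_J})\le C_v$. So $\abs{R_J}\le\delta J$ with the stated probability, and we take $q'=q_J$.
\end{proof}

\subsection{Random increments of the couplings}\label{secinc}

Fix $\eta>0$ with $(1+3\eta)\beta<d$, and set
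\[
s_n=2^{-n},\qquad J_n=\lceil n^\eta\rceil,\qquad K_n=\{1,\dots,\lceil n^{(1+3\eta)/d}\rceil\}^d .
\]
Let $n_0$ be large. For $n\ge n_0$ let $\xi_n=(\varsigma_n,z_{n,1},\dots,z_{n,J_n})$, where $\varsigma_n=\pm1$ is a fair sign and the $z_{n,j}$ are uniform in $K_n$. All these variables are independent of each other and of $\omega$. We define
\[
\varphi_n=\frac1{J_n}\sum_{j=1}^{J_n}Z_{z_{n,j}},\qquad V_n=\varsigma_ns_nZ_0\varphi_n .
\]
Let $\omega\up{n_0}=\omega$. Let $\omega\up{n+1}$ be obtained from $\omega\up n$ by changing the variables $g_{0z}$ so as to add $V_n$ to the Hamiltonian, and let $\omega\up\infty$ be the limit. We write $o(1)$ for quantities that tend to zero as $n_0\to\infty$. By \eqref{tail}, the absolute values of all the changes add up to at most
\begin{equation}\label{total}
\sum_{n\ge n_0}\epsilon^{-1}2^{-n}\exp\big(\lceil n^{(1+3\eta)/d}\rceil^\beta\big)=o(1).
\end{equation}
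In particular, all $\omega\up n$ lie in $\Omega$. This estimate is the only use of the condition $\beta<d$.

\begin{lemma}\label{leminc}
\begin{enumerate}
\item The laws of $(\omega\up\infty,\xi)$ and $(\omega,\xi)$ are at total variation distance $o(1)$.
\item Let $G\subset\Omega$ be a Borel set. The probability that exactly one of $\vartheta_y\omega$ and $\vartheta_y\omega\up\infty$ lies in $G$ is $o(1)$, uniformly in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translating a density of bounded variation by $h$ changes it in $L^1$ by at most $\abs h$ times its variation. Conditioning on $\xi$ and using \eqref{total} gives (i). For (ii), approximate $\chi_G$ in $L^1(\P)$ by a continuous function $\Omega\to[0,1]$. Its values at the two points differ by $o(1)$, by uniform continuity and \eqref{total}. The approximation errors are controlled by (i) and the invariance of $\P$.
\end{proof}

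\section{Proof of the main theorem}\label{secproof}

Suppose that $\mathbf P$ is a stationary l-bit structure for which $\cE(Z_0)\ne0$ with positive probability. We will derive a contradiction.

Let $\Omega_0$ be a shift invariant Borel set of full measure on which Lemma~\ref{lemnores} holds and an l-bit algebra exists. For $\omega\in\Omega_0$ the norm limit
\[
b_x(\omega)=\lim_{T\to\infty}M^\omega_T(Z_x)
\]
exists, and it equals $\cE(Z_x)$ for every l-bit algebra for $\omega$. By assumption, $v=\E\tr b_0^2\in(0,1]$.

\subsection{Choice of a transition}

Consider a pair $(\omega,\alpha)$ with $b_0\ne0$. Being traceless, $b_0$ is not central, so $[b_0,\sigma_x^+]\ne0$ for some $x$. For configurations $\ms,\ms'\in\{\pm1\}^{\Z^d}$ that differ at finitely many sites, let $A(\ms',\ms)$ be the matrix element of $\alpha^{-1}(A)$ between the corresponding product states. These numbers determine $A$. Since $\alpha^{-1}(b_0)$ is the diagonal part of $\alpha^{-1}(Z_0)$, there are $\ms\ne\ms'$ for which the numbers
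\[
\gamma=Z_0(\ms',\ms')-Z_0(\ms,\ms),\qquad\kappa_\pm=\sigma_x^\pm(\ms',\ms)
\]
satisfy $\gamma\kappa_+\ne0$. By countable additivity we can fix a site $x$ and $\varrho\in(0,1]$ such that, with positive probability, this is possible with $\abs\gamma>\varrho$ and $\abs{\kappa_+}>\varrho$. We now set
\[
\theta=\varrho v/8,\qquad\delta=c_0\theta^2,\qquad\eps=c_0\delta,\qquad w_n=\theta s_n,
\]
where $c_0>0$ is a sufficiently small absolute constant.

For a large finite set $K$, let $e$ be the image under $\alpha$ of the matrix unit $|\ms'_K\rangle\langle\ms_K|\in\cA_K$. It is a nonzero transition with $e^2=0$. If $\alpha^{-1}(A)\in\cA_K$, then
\[
e^*Ae=A(\ms',\ms')p,\qquad pAp=A(\ms,\ms)p,\qquad e^*Ap=A(\ms',\ms)p .
\]
For general $A$ the errors in these identities vanish as $K\uparrow\Z^d$. By separability we can therefore fix \emph{nonrandom} numbers $\gamma\in\R$ and $\kappa_\pm\in\mathbb C$, with $\varrho\le\abs\gamma\le2$, $\abs{\kappa_\pm}\le1$ and $\abs{\kappa_+}\ge\varrho$, and a \emph{nonrandom} local contraction $a$, with the following property. On an event $\cG$ with $\mathbf P(\cG)>0$, we have $\omega\in\Omega_0$, $\alpha(\cD_0)$ is an l-bit algebra for $\omega$, and it has a nonzero transition $e$ satisfying
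\begin{equation}\label{data}
\begin{gathered}
e^2=0,\qquad\norm{e-a}\le\eps,\\
\norm{e^*Z_0e-pZ_0p-\gamma p}\le\eps,\qquad\norm{e^*\sigma_x^\pm p-\kappa_\pm p}\le\eps .
\end{gathered}
\end{equation}

\subsection{From near resonance to exact resonance}

Fix a Schwartz function $\Phi\ge0$ with $\int\Phi=1$, such that $\widehat\Phi(h)=\int\Phi(u)\exp(ihu)\,du$ vanishes for $\abs h\ge1$. For $c\in\R$ we define
\[
\cF^\omega_{n,c}(A)=\int\Phi(u)\exp(-icu/w_n)\,\tau^\omega_{u/w_n}(A)\,du .
\]
This contraction keeps the part of $A$ whose frequency is within $w_n$ of $c$. For a transition, Lemma~\ref{lemfreq} gives
\begin{equation}\label{filter}
\cF^\omega_{n,c}(e)=e\,\widehat\Phi\big((\nu_e-c)/w_n\big).
\end{equation}
The main step of the proof is the following statement about the process of Section~\ref{secinc}.

\begin{lemma}\label{lemtune}
Fix $L\ge1$ and set $m_n=\exp(-Ln^{1+2\eta})$. Let $A$ be a local contraction and $c=c(\omega)$ a Borel function. The following holds outside an event of probability $o(1)$. If
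\begin{equation}\label{start}
N\big(\cF^\omega_{n_0,c}(A)\big)\ge m_{n_0},
\end{equation}
then for every l-bit algebra for $\omega\up\infty$, and every transition $e$ of it with
\begin{equation}\label{near}
\norm{e-A}\le\delta,\qquad\norm{e^*Z_0e-pZ_0p-\gamma p}\le\delta,
\end{equation}
we have
\begin{equation}\label{mass}
\tr\big(p\,\chi_{[-5s_n,5s_n]}(\nu_e-c)\big)\ge m_n\quad\text{for all } n\ge n_0 .
\end{equation}
The bound $o(1)$ is independent of $c$, and depends on $A$ only through $\abs{\supp A}$.
\end{lemma}

We first deduce the theorem, using the lemma twice. The first application finds a nonrandom frequency that is attained exactly with positive probability. The second brings two distant transitions with this frequency into exact resonance.

\begin{proof}[Proof of Theorem~\ref{thm}]
\emph{Step 1: a nonrandom frequency.}
Let $G=\{\omega:\mathbf P(\cG\mid\omega)>0\}$, so $\P(G)>0$. Let $\omega\in G$, and take a transition as in \eqref{data}. Its frequency is bounded. So for every $n$ there is $c\in\eps w_n\Z$ such that the projection $p\,\chi_{[-\eps w_n,\eps w_n]}(\nu_e-c)$ has trace at least $2^{-n}$ times a positive constant that does not depend on $n$. By \eqref{filter} and \eqref{Nlow}, for all large $n_0$ condition \eqref{start} holds with $A=a$, $L=1$ and some $c\in\eps w_{n_0}\Z$. Let $c(\omega)$ be the first such value in a fixed enumeration, and $0$ if there is none.

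By Lemmas~\ref{lemtune} and~\ref{leminc}(ii), with probability at least $\P(G)-o(1)$ the point $\omega\up\infty$ has the following property: it lies in $G$, and there is $c\in\eps w_{n_0}\Z$ such that \eqref{mass} holds for all its transitions satisfying \eqref{data}. By Lemma~\ref{leminc}(i), the points with this property have positive $\P$-measure for some $n_0=n_*$. There are only countably many values of $c$. We conclude that there are a nonrandom $c\in\R$ and a Borel event $\cG'\subset\cG$, with $\pi_0=\mathbf P(\cG')>0$, on which the transition in \eqref{data} also satisfies
\begin{equation}\label{mass1}
\tr\big(p\,\chi_{[-5s_n,5s_n]}(\nu_e-c)\big)\ge\exp(-n^{1+2\eta})\quad\text{for all } n\ge n_* .
\end{equation}

Let $\cG'_y$ be the event that the pair shifted by $y$ lies in $\cG'$. By the mean ergodic theorem,
\begin{equation}\label{rec}
\mathbf P(\cG'\cap\cG'_y)\ge\pi_0^2/2\quad\text{for infinitely many } y .
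\end{equation}
Let $\cB$ and $\cB\up y$ be the projections of $\cG'$ and $\cG'\cap\cG'_y$ to $\Omega$. Then $\cB\up y\subset\cB\cap\vartheta_y^{-1}\cB$. We set $a'=S_ya$ and $A_y=a\,a'^*$, and we will apply Lemma~\ref{lemtune} to $A_y$, with frequency $0$, $L=3$, and a new large $n_0$.

\emph{Step 2: the initial condition.}
Let $n=n_0+l$, where $l$ is a fixed integer with $10\cdot2^{-l}\le\eps\theta$. Let $\omega\in\cB$, with a transition $e$ satisfying \eqref{data} and \eqref{mass1}. Since the space of l-bit configurations is a Cantor set, there is a projection $q\le p$ in $\cD$ with
\[
\norm{(\nu_e-c)q}\le10s_n\le\eps w_{n_0},\qquad\tr q\ge\exp(-n^{1+2\eta}).
\]
Choose local projections $q_0$ and $q_1$ within $\eps$ of $q$ and $eqe^*$. Both have trace $\tr q$, since projections at distance less than one are unitarily equivalent. We have $a^*aq_0=q_0+O(\eps)$ and $aa^*q_1=q_1+O(\eps)$, and by Lemma~\ref{lemfreq},
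\begin{equation}\label{osc}
\norm{\big(\tau_t(a)-\exp(ict)a\big)q_0}+\norm{\big(\tau_t(a^*)-\exp(-ict)a^*\big)q_1}\le C\eps(1+w_{n_0}\abs t).
\end{equation}
Let $\cB_R$ be the set of $\omega\in\cB$ for which this can be done with $q_0,q_1\in\cA_{[0]_R}$. Choose $R$, depending on $n_0$, so that $\P(\cB\setminus\cB_R)\le\pi_0^2/16$ and $[0]_R\supset\{x\}\cup\supp a$. Then choose $y$ as in \eqref{rec} with $\abs y>2R$.

Suppose that $\omega$ and $\vartheta_y\omega$ both lie in $\cB_R$. Let $q_0$ be the projection for $\omega$, and let $q_1'$ be the translate by $y$ of the projection $q_1$ for $\vartheta_y\omega$. The operators $a,q_0$ and $a',q_1'$ are supported in disjoint cubes. So $Q=q_0q_1'$ is a projection, and for large $n_0$,
\[
\tr Q\ge\exp(-2n^{1+2\eta})\ge\exp(-3n_0^{1+2\eta}).
\]
Moreover $A_y^*A_yQ=Q+O(\eps)$. Using \eqref{osc} first for $a'^*$ and then for $a$, we get $\tau_t(A_y)Q=A_yQ+O(\eps(1+w_{n_0}\abs t))$. Hence $\cF^\omega_{n_0,0}(A_y)Q=A_yQ+O(\eps)$, and \eqref{start} follows from \eqref{Nlow}.

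By Lemma~\ref{leminc}, with probability at least $\pi_0^2/2-\pi_0^2/8-o(1)$ we have $\omega\up\infty\in\cB\up y$ and $\omega,\vartheta_y\omega\in\cB_R$. The errors $o(1)$ here and in Lemma~\ref{lemtune} are uniform in $y$. So for large $n_0$ there is an outcome with these properties that lies outside the exceptional event of Lemma~\ref{lemtune}. We fix one.

\emph{Step 3: the contradiction.}
Since $\omega\up\infty\in\cB\up y$, it lies in $\Omega_0$, and one of its l-bit algebras has two transitions $e,e'$ that satisfy \eqref{data} and its translate by $y$, respectively. Consider the transition $\hat e=e\,e'^*$, and set $\hat p=\hat e^*\hat e$ and $p'=e'e'^*$. Then $\hat e=A_y+O(\eps)$. Each of $e,e^*,Z_0,\sigma^\pm_x$ commutes with each of $e',e'^*,\sigma^\pm_{x+y}$ up to $O(\eps)$. Therefore $\hat p=pp'+O(\eps)$ and
\[
\hat e^*Z_0\hat e-\hat pZ_0\hat p=(e^*Z_0e-pZ_0p)p'+O(\eps)=\gamma\hat p+O(\eps).
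\]
So $\hat e$ satisfies \eqref{near}. By \eqref{mass} and compactness, there is an l-bit configuration at which $\hat p=1$ and $\nu_{\hat e}=0$. Also $\hat e^2=0$, because $\hat e^2$ is a partial isometry of norm $O(\eps)$.

On the other hand,
\[
e'\sigma^\mp_{x+y}p'=e'\big(e'^*\sigma^\pm_{x+y}e'^*e'\big)^*e'^*=\overline{\kappa_\pm}\,p'+O(\eps),
\]
and hence
\[
\hat e^*F_{x,x+y}\,\hat p=\sum_\pm(e^*\sigma_x^\pm p)(e'\sigma^\mp_{x+y}p')+O(\eps)=\big(\abs{\kappa_+}^2+\abs{\kappa_-}^2\big)\hat p+O(\eps).
\]
As $\eps\le c_0^2\varrho^2$, the function $\cE(\hat e^*F_{x,x+y})$ does not vanish anywhere on $\{\hat p=1\}$. This contradicts Lemma~\ref{lemnores}(ii).
\end{proof}

\subsection{Comparison with a reference Hamiltonian}

It remains to prove Lemma~\ref{lemtune}. We fix $L$, $A$ and $c$ as in its statement.

By dominated convergence we can fix $T_0$ and $\ell$ such that $\norm{M_{T_0}(Z_0)-b_0}$ and $\norm{b_0-\Pi_{0,\ell}b_0}$ have expectations less than $\delta$.

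By \eqref{pinch}, for each $\omega\in\Omega_0$ there is a finite list of conserved unitaries $u_i$, and a list of local operators $\hat u_i$ from a fixed countable dense set, such that
\begin{equation}\label{class}
\big\lVert\avg_iu_iZ_0u_i^*-b_0\big\rVert\le\delta,\qquad\norm{u_i-\hat u_i}\le\delta^2 .
\end{equation}
Up to a null set, this divides $\Omega_0$ into countably many Borel \emph{classes}, on each of which one list $(\hat u_i)$ can be used.

We call an outcome $(\omega,\xi)$ \emph{regular} if the following conditions hold. In (b) and (c), $M_{T_0}$ and $b_z$ refer to $\omega\up\infty$.
\begin{enumerate}
\item[(a)] $\omega$ and $\omega\up\infty$ belong to the same class, and no $z_{n,j}$ lies in the support of $A$ or of one of the operators $\hat u_i$ of that class.
\item[(b)] For all $n\ge n_0$, \eqref{steer1} holds with $K=K_n$, and $\avg_{z\in K_n}\norm{M_{T_0}(Z_z)-b_z}\le\delta$.
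\item[(c)] For all $n\ge n_0$,
\begin{equation}\label{sample}
\avg_{j\le J_n}\norm{M_{T_0}(Z_{z_{n,j}})-b_{z_{n,j}}}\le2\delta .
\end{equation}
\end{enumerate}
An outcome is regular with probability $1-o(1)$. For (a), we restrict to finitely many classes of nearly full measure, and use Lemma~\ref{leminc}(ii) and $\sum_nJ_n/\abs{K_n}<\infty$. For (b) and (c), Lemma~\ref{leminc}(i) allows us to replace $\omega\up\infty$ by $\omega$. Then (b) follows from the pointwise ergodic theorem for cubes, and (c) from (b) and Hoeffding's inequality, since $\sum_n\exp(-\delta^2J_n/2)<\infty$. These bounds depend on $A$ only through $\abs{\supp A}$.

The \emph{history at time $n$} is $(\omega,\xi_{n_0},\dots,\xi_{n-1})$. We call it \emph{safe} if its continuation is regular with conditional probability at least $1-\delta$. By Doob's maximal inequality,
\begin{equation}\label{safe}
\text{with probability $1-o(1)$, the histories at all times are safe.}
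\end{equation}
A \emph{reference} for the history at time $n$ consists of a regular continuation $(\omega,\xi')$ of it, with limit point $\omega'$, an l-bit algebra $\cD$ for $\omega'$, and a transition $e$ of $\cD$ satisfying \eqref{near}.

Given a reference, we let $\tau,M_T,\cE,b_z,\nu_e$ refer to $\omega'$ and $\cD$. For $k=n,n+1$, the Hamiltonian of $\omega\up k$ is that of $\omega'$ plus $Z_0\psi_k$, where
\[
\psi_n=-\sum_{l\ge n}\varsigma'_ls_l\varphi'_l,\qquad\psi_{n+1}=\psi_n+\varsigma_ns_n\varphi_n .
\]
Here primes refer to $\xi'$. We define
\begin{equation}\label{nuk}
D_k=b_0\,\cE(\psi_k)\in\cD,\qquad\nu_k=\nu_e+e^*D_ke-D_kp .
\end{equation}

\begin{lemma}\label{lemcomp}
Let $n_0$ be large, fix a reference for the history at time $n$, and let $k\in\{n,n+1\}$. Suppose the history at time $k$ is safe. If $k=n+1$, suppose also that \eqref{sample} holds for $\omega'$ and the sites of $\xi_n$. Then
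\begin{equation}\label{comp}
\Big\lVert\cF^{\omega\up k}_{k,c}(A)-e\,\widehat\Phi\big((\nu_k-c)/w_k\big)\Big\rVert\le\frac1{10} .
\end{equation}
\end{lemma}

\begin{proof}
Write $s=s_n$, $T=\delta/s$, $\psi=\psi_k$ and $U=Z_0\psi$, so $\norm U\le3s$. Let $u_i$ be the unitaries in \eqref{class} for $\omega'$.

Consider a random continuation of the history at time $k$, with limit point $\omega''$. Its Hamiltonian is that of $\omega'$ plus $U+W$, where $\norm W\le2s$. Because of the signs, $W$ has mean zero. If the continuation is regular, then $\omega''$ and $\omega'$ are in the same class, so $\omega''$ has conserved unitaries within $2\delta^2$ of the $u_i$. In that case \eqref{two} gives $M_T([U+W,u_i])=O(\delta s)$. The other continuations have total probability at most $\delta$. Averaging over all continuations, we find $M_T([U,u_i])=O(\delta s)$, that is,
\[
M_T(U)=M_T(u_iUu_i^*)+O(\delta s).
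\]

The operator $\psi$ commutes with $\hat u_i$. This follows from (a) for the reference and, when $k=n+1$, from the existence of a regular continuation of the history at time $k$. Thus $u_i\psi u_i^*=\psi+O(\delta s)$. Averaging over $i$ and using \eqref{class}, we get $M_T(U)=b_0M_T(\psi)+O(\delta s)$. For large $n_0$ we have $T_0\le\delta T$, so \eqref{blocks} and \eqref{sample} give $M_T(\psi)=\cE(\psi)+O(\delta s)$. Therefore $M_T(U)=D_k+O(\delta s)$.

Lemmas~\ref{lemavg} and~\ref{lemfreq} now yield
\[
\tau_t^{\omega\up k}(A)=e\exp(it\nu_k)+O\big(\delta(1+s\abs t)^2\big).
\]
Since $w_k\ge\theta s/2$, integration against $\Phi$ bounds the left side of \eqref{comp} by $C\delta/\theta^2=Cc_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemtune}]
Call the history at time $n$ \emph{tuned} if $N\big(\cF^{\omega\up n}_{n,c}(A)\big)\ge m_n$. This property does not involve any choice of l-bits.

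Fix a history at time $n$ that is safe, tuned, and has a reference. Fix one reference, and then draw $\xi_n$. We claim that, for large $n_0$,
\begin{equation}\label{step}
\operatorname{Prob}\{\text{the history at time $n+1$ is safe but not tuned}\}\le C_v\exp(-\delta^2J_n/2).
\end{equation}

By \eqref{comp} with $k=n$ and \eqref{Nup},
\begin{equation}\label{massn}
\tr\big(p\,\chi_{[-w_n,w_n]}(\nu_n-c)\big)\ge m_n .
\end{equation}
Subdividing $[-w_n,w_n]$, we find a number $\abs h\le w_n$ and a projection $q\le p$ in $\cD''$, neither depending on $\xi_n$, with
\[
\tr q\ge\delta m_n/3,\qquad\norm{(\nu_n-c-h)q}\le\delta w_n .
\]
For large $n_0$ we have $\delta^{2J_n}\tr q\ge m_{n+1}$, because $\log(m_n/m_{n+1})\ge n^{2\eta}$. Since $\abs{K_n}\ge n^{1+3\eta}$, condition \eqref{steer2} holds with $K=K_n$ and $J=J_n$. We condition on $\varsigma_n$ and apply Lemma~\ref{lemsteer} with $t=-\varsigma_nh/(\gamma s_n)$, noting that $\abs t\le\theta/\varrho=v/8$. We also apply Hoeffding's inequality, using (b) for the reference. Outside an event whose probability is bounded as in \eqref{step}, the sites of $\xi_n$ satisfy \eqref{sample} for $\omega'$, and there is a projection $q'\le q$ in $\cD''$ with
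\begin{equation}\label{qprime}
\tr q'\ge m_{n+1},\qquad\big(\varsigma_ns_n\gamma\,\cE(\varphi_n)+h\big)q'=O(\delta s_n).
\end{equation}

Suppose in addition that the history at time $n+1$ is safe. Then $\varphi_n$ commutes with $A$, by (a). From \eqref{equiv} and \eqref{near} we get
\[
e^*\cE(\varphi_n)e=\cE(\varphi_n)p+O(\delta),\qquad e^*b_0e-b_0p=\gamma p+O(\delta).
\]
Since $e^*b_0\cE(\varphi_n)e=(e^*b_0e)(e^*\cE(\varphi_n)e)$, it follows from \eqref{nuk} that
\[
\nu_{n+1}-\nu_n=\varsigma_ns_n\gamma\,\cE(\varphi_n)p+O(\delta s_n).
\]
Together with \eqref{qprime}, this gives $(\nu_{n+1}-c)q'=O(\delta s_n)$, and hence
\[
e\,\widehat\Phi\big((\nu_{n+1}-c)/w_{n+1}\big)q'=eq'+O(\delta/\theta).
\]
By \eqref{comp} with $k=n+1$ and \eqref{Nlow}, the history at time $n+1$ is tuned. This proves \eqref{step}.

The right side of \eqref{step} is summable in $n$. In view of \eqref{safe}, the following holds with probability $1-o(1)$: the outcome is regular, all its histories are safe, and whenever one of them is tuned and has a reference, the next one is tuned.

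Take such an outcome, assume \eqref{start}, and let $\cD$ and $e$ be as in the lemma. Then the outcome itself, together with $\cD$ and $e$, is a reference for each of its histories. By induction they are all tuned. So \eqref{massn} holds for this reference and every $n\ge n_0$. Since $\norm{\nu_n-\nu_e}\le2\norm{D_n}\le4s_n$ and $w_n\le s_n$, we obtain \eqref{mass}.
\end{proof}

\section{Quasi-local diagonalization in finite volume}\label{seccor}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that unitaries $U=U_\La$ as in the statement exist for arbitrarily large cubes. We will construct a stationary l-bit structure that contradicts Theorem~\ref{thm}.

We first show that the l-bits overlap the spins. The Hamiltonian $H^\La$ commutes with $Z_\La=\sum_{y\in\La}Z_y$. Adding $h$ to all the fields shifts the spectrum in the $N$-particle sector by $\lambda Nh$. As the fields have a density, the spectra of different sectors are almost surely disjoint. So every eigenvector of $H^\La$ is an eigenvector of $Z_\La$, and $U^*Z_\La U\in\cD_0$.

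Let $\cE_0$ be the conditional expectation onto $\cD_0$, and let $B_x=\cE_0(U^*Z_xU)$. Then $\sum_{y\in\La}B_y=U^*Z_\La U$, so
\begin{equation}\label{sumrule}
\sum_{y\in\La}\tr(B_xB_y)=\tr(Z_xZ_\La)=1\quad\text{for all } x\in\La .
\end{equation}
If $\abs{x-y}>2r$, the contractions $\cE_0\Pi_{x,r}(U^*Z_xU)$ and $\cE_0\Pi_{y,r}(U^*Z_yU)$ are traceless and have disjoint supports. By \eqref{ql}, it follows that $\E\abs{\tr(B_xB_y)}\le4\zeta(r)$. So there is $R$, depending only on $\zeta$ and $d$, such that the terms of \eqref{sumrule} with $\abs{x-y}>R$ contribute at most $\frac12$ in expectation. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{memory}
\E\,(\tr B_x^2)^{1/2}\ge\tfrac12(2R+1)^{-d}\quad\text{for all } x\in\La .
\end{equation}

Now let $X$ be uniform in $\La$ and independent of everything else, and set
\[
\alpha_\La(A)=S_{-X}\big(U\,S_X(A)\,U^*\big).
\]
Given integers $r(x,k)$, consider the set of $\alpha\in\Aut(\cA)$ with
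\[
\dist\big(\alpha^{\pm1}(\sigma^j_x),\cA_{[x]_{r(x,k)}}\big)\le1/k\quad\text{for all } x\in\Z^d,\ j=1,2,3,\ k\ge1 .
\]
This set is compact. Indeed, the images of each generator under $\alpha^{\pm1}$ range over a totally bounded subset of $\cA$, so every sequence has a subsequence along which $\alpha$ and $\alpha^{-1}$ converge pointwise to mutually inverse homomorphisms. The bounds \eqref{ql} hold trivially for $x\notin\La$. By Markov's inequality, we can choose the $r(x,k)$ so that $\alpha_\La$ belongs to this set with probability as close to one as we wish, uniformly in $\La$.

The laws of $(\vartheta_X\omega,\alpha_\La)$ are therefore tight. Let $\mathbf P$ be a weak limit along a sequence of growing cubes. Its first marginal is $\P$. It is shift invariant, because the total variation distance between the laws of $X$ and $X+y$ tends to zero.

The operators $\alpha_\La(Z_x)$ are conserved by the dynamics of $\vartheta_X\omega$ in the volume $\La-X$, which contains any given cube with probability tending to one. The finite volume dynamics converge uniformly on $\Omega$ and on compact subsets of $\cA$. Hence, for each $x$ and $t$, the bounded continuous function $\norm{\tau^\omega_t(\alpha(Z_x))-\alpha(Z_x)}$ has $\mathbf P$-expectation zero. So $\mathbf P$ is a stationary l-bit structure.

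Finally, $\big(\tr\,(\cE_0\alpha^{-1}(Z_0))^2\big)^{1/2}$ is a bounded continuous function of $\alpha$, and its $\mathbf P$-expectation is positive by \eqref{memory}. Theorem~\ref{thm} says that it vanishes almost surely.
\end{proof}

\appendix

\section{Averaging of weak perturbations}\label{app}

We prove Lemma~\ref{lemavg}. We have $\tau_t^U(A)=\Gamma_t\tau_t(A)\Gamma_t^*$, where the unitaries $\Gamma_t\in\cA$ solve $\Gamma_t'=i\Gamma_t\tau_t(U)$ with $\Gamma_0=1$ \cite[Section~5.4.1]{BR}. Let $I(t)=\int_0^t\tau_u(U-D)\,du$. By \eqref{blocks} with $T=\delta/s$, we have $\norm{I(t)}\le C\delta(1+s\abs t)$. Since $D$ is conserved,
\[
\Gamma_t\exp(-itD)-1=i\int_0^t\Gamma_uI'(u)\exp(-iuD)\,du .
\]
Integration by parts bounds the norm of the right side by
\[
\big(1+(\norm U+\norm D)\abs t\big)\sup_{\abs u\le\abs t}\norm{I(u)}\le C\delta(1+s\abs t)^2,
\]
and the lemma follows.

\end{document}
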